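# Cohomology-free vector fields on simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth vector field $X$ on a closed manifold is *cohomology-free* if every smooth function $\varphi$ can be written as $\mathcal L_Xu+c$, with $u$ smooth and $c$ constant. Katok conjectured that every such field is conjugate to a Diophantine constant field on a torus. Kocsard, after proving this in dimension $3$, asked whether in higher dimensions the manifold must at least fiber over the circle. We show that the simply connected manifold $\mathrm{SU}(2)^r$ carries a cohomology-free vector field for every sufficiently large $r$. So the conjectures of Katok and of Greenfield and Wallach fail even in this weak form. The same manifolds carry cohomology-free diffeomorphisms.

## 1. Introduction

### 1.1. Cohomological Equations

Let $X$ be a smooth vector field on a closed manifold. To find an invariant volume form, to trivialize a time change, or to carry out a step of a KAM scheme, one has to solve the *cohomological equation*
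$$\mathcal L_Xu=\varphi-c.\tag{1.1}$$
The function $\varphi$ is given, and the unknowns are a function $u$ and a constant $c$. For a diffeomorphism $f$, the left side is replaced by $u\circ f-u$.

There are two obstructions to smooth solutions. The system may have invariant distributions other than the multiples of one invariant measure. Small divisors may also prevent the range of $\mathcal L_X$ from being closed.

### 1.2. Cohomology-free Dynamical Systems

**Definition 1.1.** A smooth vector field or diffeomorphism is *cohomology-free* if its cohomological equation has a solution $(u,c)$, with $u$ smooth, for every smooth $\varphi$.

Fourier series show that Diophantine constant fields on tori have this property.

**Conjecture 1.2** (Katok [Hu, Ka]). *Every cohomology-free vector field on a closed connected orientable manifold is smoothly conjugate to a Diophantine constant field on a torus.*

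Greenfield and Wallach [GW] had made the same conjecture for *globally hypoelliptic* fields, those for which a distribution $u$ is smooth as soon as $\mathcal L_Xu$ is. The two classes coincide [CC, Fo]. The question for diffeomorphisms goes back to Herman (see [Kar]).

F. and J. Rodriguez Hertz [RR] proved that a cohomology-free flow fibers over a Diophantine flow on $\mathbb T^{\beta_1}$, where $\beta_1$ is the first Betti number. With this theorem and Taubes' proof of the Weinstein conjecture, Kocsard [Ko], Forni [Fo] and Matsumoto [Ma] settled dimension $3$. The conjecture also holds for homogeneous flows and partially hyperbolic flows [FFR], and on nilmanifolds [Sa].

In the other direction, Avila, Fayad and Kocsard [AFK] used the Anosov–Katok method to remove the first obstruction on some manifolds $\mathbb T\times P$ other than tori. Karaliolios [Kar] showed that such fast approximation schemes do not remove the second.

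The theorem of [RR] says nothing when $\beta_1=0$. Kocsard [Ko, Problem 5.1] therefore asked whether every cohomology-free flow fibers over a linear flow on the circle, and in particular whether $\beta_1\geq1$.

### 1.3. Main Results and Outline of this Work

**Theorem A.** *For every sufficiently large $r$ there is a $C^\infty$ cohomology-free vector field $X$ on $\mathrm{SU}(2)^r$.*

**Theorem B.** *The field $X$ can be chosen so that its time-$t$ map is a cohomology-free diffeomorphism for almost every $t>0$.*

**Corollary 1.3.** *The Katok and Greenfield–Wallach conjectures, and their analogue for diffeomorphisms, fail on simply connected manifolds. A cohomology-free flow need not have any nontrivial linear flow on a torus as a continuous factor.*

For the last assertion, a continuous factor map to the circle lifts to a bounded real function, so the flow on that circle is stationary.

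We obtain $X$ as a limit of conjugates of small perturbations $Y_n$ of a translation field. The perturbation $Y_n$ is supported in long thin flow boxes. While an orbit crosses a box, $Y_n$ rotates single factors of $\mathrm{SU}(2)^r$, and commutators of these rotations reproduce the effect of the much more oscillating field $Y_{n+1}$. This makes the limit smooth although consecutive scales are only polynomially apart.

At every stage of this computation, factors are kept multiplied by oscillating Haar-distributed elements. This gives superpolynomial cancellation in ergodic averages. The factors that locate the boxes cannot be treated in this way, so two groups of factors take that role in turn.

Several ideas are borrowed. Limits of conjugates go back to Anosov and Katok [AK]. Berger, Gourmelon and Helfter [BGH] used commutators to prescribe the return map of a map close to the identity. Evaluating formulas by commutators, on registers of unknown content, is due to Barrington [Ba] and to Ben-Or and Cleve [BC]. Hierarchies in which each level simulates the next appear in the work of Gács [Ga]. Masking all intermediate values of a computation comes from cryptography [ISW].

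In Section 2 we reduce the theorems to two propositions. Section 3 contains the tools, and Sections 4 and 5 prove the propositions. Section 6 lists some open problems.

### 1.4. Notation and Conventions

We write $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $Xu=\mathcal L_Xu$, and $\Phi_X^t$ for the flow of $X$. Let $K$ be the group of unit quaternions, and let $M=K^r$ with a bi-invariant metric.

Three integers are fixed, in this order: a large power of two $b$, any $r\geq6b+18$, and $\rho\geq b$ large in terms of $b$ and $r$. **Exponents denoted by $C$ are absolute**: they may change from line to line, but they do not depend on $b$, $r$ or $\rho$. Thus we may assume $b\gg C$. Multiplicative constants may depend on everything except $n$.

Put $\lambda_n=2^{\rho^n}$. At *level* $n$ we write
$$\lambda=\lambda_n,\qquad\Lambda=\lambda_{n+1}=\lambda^\rho.$$
All statements concern large $n$. An object is *fixed* if it belongs to a finite list independent of $n$. A sequence $f_n$ of numbers, functions, fields or maps

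- has *frequency* $N_n$ if $\|f_n\|_{C^k}=O(N_n^k)$ for every $k\geq0$;
- is *moderate* if each $C^k$ norm is $O(\lambda^A)$ for some $A=A(k)$;
- is *subpolynomial* if each $C^k$ norm is $O(\lambda^\epsilon)$ for every $\epsilon>0$;
- is *negligible* if each $C^k$ norm is $O(\lambda^{-A})$ for every $A$.

These bounds are uniform in any further indices. We write $f_n\approx g_n$ when the difference is negligible. Frequencies multiply under composition. By interpolation, a moderate sequence which is negligible in $C^0$ or $L^2$ is negligible. Note that $A^n$ is subpolynomial for every constant $A$.

## 2. Proof of Theorems A and B

Fix $\kappa\in C_c^\infty(0,1)$ with $\kappa\geq0$ and $\int\kappa=1$, and put
$$\mathcal A^X_{T,\xi}\varphi=\int\kappa(s)e^{-i\xi Ts}\,\varphi\circ\Phi_X^{Ts}\,ds.$$
Both theorems follow from the next two propositions.

**Proposition 2.1.** *There are an absolute constant $C_*$, a Killing field $X_\alpha$, a moderate sequence of vector fields $Y_n$, and diffeomorphisms $H_n$ of $M$ such that:*

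1. $\|Y_n-X_\alpha\|_{C^1}\leq\lambda_n^{-1}$;
2. $H_n$ *and* $H_n^{-1}$ *have frequency* $\lambda_{n+1}^{C_*/3}$;
3. $(H_n)_*Y_{n+1}\approx Y_n$.

**Proposition 2.2.** *These objects can be chosen so that the following holds for almost every $s>0$. If $X_n\approx Y_n$ and $\varphi_n$ has frequency $\lambda_n^{C_*}$, then there are constants $c_n$ for which*
$$\sup_{T\geq\lambda_{n+2}^b,\ \xi\in s\mathbb Z}\ \big\|\mathcal A^{X_{n+2}}_{T,\xi}\big((\varphi_n-c_n)\circ H_n\circ H_{n+1}\big)\big\|_{C^0}$$
*is negligible.*

### 2.1. Proof of Theorem A

Fix $n_0$ large and let $\tilde H_n=H_{n_0}\circ\dots\circ H_{n-1}$. The constants in the chain rule grow at most exponentially in $n$, so $\tilde H_n^{\pm1}$ has frequency $\lambda_n^{C_*}$. By (3), consecutive terms of $(\tilde H_n)_*Y_n$ have negligible difference. They converge in $C^\infty$ to a field $X$, and $X_n:=\tilde H_n^*X\approx Y_n$.

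Since $X_\alpha$ is Killing, (1) shows that $D\Phi_{X_n}^t$ is bounded for $|t|\leq\lambda_n$. By induction in the variational equations, the higher derivatives are polynomially bounded in $\lambda_n$ on that interval. Hence
$$\|\Phi_X^t\|_{C^k}\ \text{grows at most polynomially in }t,\text{ for each }k.\tag{2.1}$$

Let $\varphi$ be smooth and put $T_n=\lambda_{n+2}^b$. Apply Proposition 2.2 to $\varphi\circ\tilde H_n$. The case $\xi=0$, $T=T_{n+1}$ shows that $c_{n+1}-c_n$ is negligible. So $c_n$ has a limit $c$, and
$$\sup_{\xi\in s\mathbb Z}\|\mathcal A^X_{T_n,\xi}(\varphi-c)\|_{C^0}\ \text{is negligible}.\tag{2.2}$$

Write $\mathcal A_n=\mathcal A^X_{T_n,0}$ and
$$\mathcal G_n\varphi=-\int\kappa(s)\int_0^{T_ns}\varphi\circ\Phi_X^t\,dt\,ds,$$
so that $X\mathcal G_n=I-\mathcal A_n$. Define
$$u=\sum_{n\geq n_0}\mathcal G_n\mathcal A_{n-1}\cdots\mathcal A_{n_0}(\varphi-c).$$
The operators $\mathcal A_n$ commute and do not increase the $C^0$ norm. So the terms are negligible in $C^0$ by (2.2), and they are moderate by (2.1). The series therefore converges in $C^\infty$. Applying $X$ makes it telescope to $Xu=\varphi-c$. $\square$

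### 2.2. Proof of Theorem B

Let $s$ be as in Proposition 2.2, and put $t=2\pi/s$ and $f=\Phi_X^t$. Poisson summation gives
$$\sum_j\frac t{T_n}\kappa\Big(\frac{jt}{T_n}\Big)(\varphi-c)\circ f^j=\sum_{\xi\in s\mathbb Z}\mathcal A^X_{T_n,\xi}(\varphi-c).$$
The terms on the right satisfy (2.2). They are also $O((1+\xi^2)^{-1})$, by two integrations by parts. Their sum is thus negligible in $C^0$.

Normalize the weights on the left to numbers $p_j$ of sum $1$. Now repeat the last paragraph of §2.1 with $\mathcal A_n\varphi=\sum_jp_j\varphi\circ f^j$ and $\mathcal G_n\varphi=-\sum_jp_j\sum_{0\leq i<j}\varphi\circ f^i$. $\square$

## 3. General Tools

### 3.1. The Linear Flow

The field $\mathbb Q(\cos(\pi/2b))$ is totally real of degree $b$ and contains $\sqrt2$. Let $\alpha=(1,\sqrt2,\alpha_3,\dots,\alpha_b)$ be a basis of its ring of integers, with positive entries. Taking norms gives
$$|k\cdot\alpha|\geq c|k|^{1-b}\qquad(k\in\mathbb Z^b\setminus\{0\}).\tag{3.1}$$
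By Dirichlet's unit theorem there is a unit $\mu=\mu_n>0$ whose other conjugates have modulus comparable to $\lambda$. Multiplication by $\mu$ gives $A_n\in\mathrm{GL}(b,\mathbb Z)$ with
$$A_n\alpha=\mu\alpha,\qquad\mu\asymp\lambda^{1-b},\qquad\|A_n\|=O(\lambda),\qquad\|A_n^{-1}\|=O(\lambda^{b-1}).$$

We call the factors of $M$ *registers*. We form six *blocks* of $b$ registers, grouped into two *teams* of three blocks. The remaining registers are *spare*. An element $t\in\mathbb T^b$ acts on $M$ by multiplying the $l$-th register of every block on the left by $e^{\mathbf it_l}$. Let $X_\alpha$ be the generator in the direction $\alpha$, with flow $\Phi_\alpha^t$. From now on, *invariant* means $\mathbb T^b$-invariant.

Write each quaternion as $y^0+y^1\mathbf j$ with $y^0,y^1$ complex. For a block $\beta$ and $c\in\{0,1\}^b$, the angles $\theta^{\beta,c}=(\arg y_{\beta,l}^{c_l})_l$ are defined on an invariant open set, where $\theta^{\beta,c}(t\cdot y)=\theta^{\beta,c}(y)+t$. Fix invariant functions $\chi_c(y_\beta)\geq0$ supported in these sets, with $\sum\chi_c^2=1$. A *wave* is a function
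$$\chi_c\,e^{ik\cdot\theta^{\beta,c}},\qquad k\in\mathbb Z^b.$$

The *reduced coordinates* relative to a block $\beta$ are:

- the points $y_{\beta,l}^{-1}\mathbf i\,y_{\beta,l}\in S^2$;
- $w_j=y_{\beta,l}^{-1}y_j$, if $j$ is the $l$-th register of another block;
- $w_j=y_j$, if $j$ is spare.

They identify $M/\mathbb T^b$ with $(S^2)^b\times K^{r-b}$.

An *elementary field* $V$ with *target* $j$ generates $w_j\mapsto e^{s\iota}w_j$ or $w_j\mapsto w_je^{s\iota}$, where $\iota\in\{\mathbf i,\mathbf j,\mathbf k\}$, and fixes the other registers. It commutes with $\mathbb T^b$. A *gate* is a map $y\mapsto\Phi_V^{F(y)}(y)$ whose *coefficient* $F$ does not depend on the target. We denote it by $\exp(FV)$.

### 3.2. Windows

At level $n$, the first team is the *clock* if $n$ is odd, and the second if $n$ is even. Number the blocks of the clock $1,2,3$. Put $z^{\beta,c}=A_n\theta^{\beta,c}$ and
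$$\zeta_\beta=\big(\chi_c\exp(iz_\beta^{\beta,c})\big)_c\in\mathbb S\qquad(\beta=1,2,3),$$
where $\mathbb S$ is the unit sphere of $\mathbb C^{2^b}$. The map $\zeta\colon M\to\mathbb S^3$ sends $X_\alpha$ to $\mu Z$, where $Z$ generates $\zeta_\beta\mapsto e^{i\alpha_\beta t}\zeta_\beta$. Here $\mathbb S^3$ is the threefold product, and $Z$ does not depend on $n$.

**Lemma 3.1.** *For each pair $Q\subset\{1,2,3\}$ there are finitely many closed flow boxes $D\times I\subset\mathbb S^Q$ and a smooth function $\tau_Q$ on $\mathbb S^Q$ such that:*

1. *each box has coordinates $(x,\vartheta)$, where $x$ lies in the unit disc $D$, $Zx=0$, and $\vartheta=\arg\zeta_{\beta,c}$ for some $\beta\in Q$ and some $c$;*
2. *the preimages in $\mathbb S^3$ of all the boxes, for all pairs $Q$, are disjoint;*
3. *$Z\tau_Q=1$ outside the cores $D'\times I'$, where $D'$ is a smaller concentric disc and $I'$ is the middle third of $I$.*

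*Proof.* We use a standard fact about cross-sections (compare [BW]). An open set meeting every orbit contains finitely many disjoint closed discs, lying in hypersurfaces $\{\arg\zeta_{\beta,c}=\text{const}\}$, whose interiors meet every orbit. Compactness gives such discs, possibly intersecting. Suppose the first few have been made disjoint. Each point of the next disc has a neighborhood which the flow carries off their union for an open set of small times. Cover that disc by finitely many such small discs, and move them by distinct times.

Apply this in $\mathbb S$, and take neighborhoods of the union of the discs and of a small translate of it. We get disjoint open sets $O,O'\subset\mathbb S$, each meeting every orbit. The sets $\{\zeta_\beta\in O,\ \zeta_{\beta+1}\in O'\}$, with $\beta$ taken modulo $3$, are disjoint. Each meets every orbit, because $\alpha_\beta/\alpha_{\beta+1}$ is irrational. Applying the fact inside them and thickening the discs gives (1) and (2).

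Take $g\geq0$ supported in the interiors of the cores in $\mathbb S^Q$, and positive somewhere on every orbit. Then $p=\int_0^Tg\circ\Phi_Z^t\,dt>0$ for large $T$. The function $1=\int_0^T(g\circ\Phi_Z^t)/p\,dt$ differs from $\int_0^Tg/(p\circ\Phi_Z^{-t})\,dt$ by a smooth coboundary $Z\tau_Q$. This gives (3). $\square$

The preimages in $M$ of the boxes are the *windows*. In a window, with $\beta,c$ as in (1), we use reduced coordinates relative to $\beta$. We denote by $\hat z\in\mathbb T^b$ the value of $z^{\beta,c}$ at the point where the $X_\alpha$-orbit entered:
$$\hat z=z^{\beta,c}-(\vartheta-\min I)\,\alpha/\alpha_\beta.$$
The reduced coordinates, $x$ and $\hat z$ are constant along $X_\alpha$.

Fix cutoffs $\upsilon_0(x),\upsilon_1(x),\dots$ supported in the interior of $D$, with $\upsilon_0=1$ on $D'$ and $\upsilon_{i+1}=1$ near the support of $\upsilon_i$. Only boundedly many will be used.

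### 3.3. The Mask

**Lemma 3.2.** *There is a smooth null-homotopic map $\mathfrak m\colon\mathbb T^6\to K$ sending Haar measure to Haar measure.*

*Proof.* On $\mathbb T^4$ let $p=(\sin x_1+i\sin x_2)/\sqrt2$, $q=(\cos x_1+i\cos x_2)/\sqrt2$ and $f_0=|p|^2=1-|q|^2$. We modify $f_0$ so that the singularities of its distribution cancel in pairs.

Add $\epsilon\chi(x_1,x_2)(\cos x_3+\cos x_4)$, where the cutoff $\chi$ is supported near the saddles of $f_0$ in $\mathbb T^2$ and equals $1$ around them. For small $\epsilon$, each saddle gives four nondegenerate critical points. They have indices $1,2,2,3$ and values $\frac12-2\epsilon,\frac12,\frac12,\frac12+2\epsilon$.

For each saddle, insert near regular points of the level $\frac12$ two rescaled copies of the local model of a cancelling pair [Mi, §8]. One has indices $3,4$ and values $\frac12-2\epsilon,\frac12$. The other has indices $0,1$ and values $\frac12,\frac12+2\epsilon$. Call the result $f$. Its isolated critical points fall into pairs with equal values and indices differing by two.

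Choose a volume form which is a constant multiple of Lebesgue measure in Morse charts at these points, and in the coordinates $(p,x_3,x_4)$ and $(q,x_3,x_4)$ near $\{f=0\}$ and $\{f=1\}$. Use the same constant in all charts, and normalize the total mass to $1$.

At the two points of a pair, $f$ is a constant plus $\mathcal Q(u)\pm|v|^2$, with $u,v\in\mathbb R^2$ and $\mathcal Q$ quadratic. Localize at both points by the same cutoff $g(u)g_1(|v|^2)$, where $g_1$ is constant near $0$. Up to translation and a constant factor, the two contributions to the distribution of $f$ add up to the convolution of $\mathcal Q_*(g\,du)$ with $\pi g_1(|t|)$. This is smooth. Hence $f$ has a smooth positive density on $[0,1]$, constant near the endpoints.

Let $\mathcal F$ be its distribution function. Then $\mathcal F(f)$ is uniformly distributed, and
$$\tilde p=p\sqrt{\mathcal F(f)/f_0},\qquad\tilde q=q\sqrt{(1-\mathcal F(f))/(1-f_0)}$$
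are smooth. So $e^{\mathbf ix_5}(\tilde p+\tilde q\,\mathbf j)e^{\mathbf ix_6}$ is Haar distributed. Each of its three factors is null-homotopic, the middle one because it is homotopic to a map factoring through $\mathbb T^2$. Finally, Moser's theorem [Mo] turns our volume form into the Haar measure of $\mathbb T^4$. $\square$

Subdividing a null-homotopy, we write $\mathfrak m=\prod_\nu e^{F_\nu\iota_\nu}$. The product is finite, the $F_\nu$ are smooth real functions, and $\iota_\nu\in\{\mathbf i,\mathbf j,\mathbf k\}$. Every null-homotopic map from a closed manifold to $K$ has such a factorization. Put $\mathfrak m_s=\prod_\nu e^{sF_\nu\iota_\nu}$.

### 3.4. Words

Choose smooth real functions $\ell_1,\ell_2,h_1,h_2$ on the circle with $2\cos h_1+2\cos h_2=1$, and with $\ell_\nu(g)\equiv g\pmod{2\pi}$ wherever $\cos h_\nu(g)\neq0$. For every integer $N$,
$$\cos(Ng+\gamma)=\sum_{\nu,\pm}\cos\big(N\ell_\nu(g)\pm h_\nu(g)+\gamma\big).\tag{3.2}$$

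We work in one window, with pair $Q$. The *primitives* are the constant $1$, the coordinates of $x$, the real components of the reduced coordinates, and the functions $\ell_\nu(\hat z_l)$ and $h_\nu(\hat z_l)$. A *formula* is a real linear combination of primitives and of cosines of formulas of smaller depth.

A *letter* is a gate with target outside $Q$ whose coefficient is the product of a constant, a cutoff $\upsilon_i$, and either a primitive or a fixed function of two spare registers. A *word* is a list of letters, performed from left to right.

**Lemma 3.3.** *Let $V$ have target outside $Q$, and let $F$ be a formula not involving that target. For each cosine term, at every depth, choose two auxiliary spare registers not involved in $F$ and different from the target of that term. (The target of the argument of a cosine is its first auxiliary register.) Then $\exp(\upsilon_iFV)$ is a word. Its length is bounded by a constant times the number of terms, and its constants are $O(1+\text{the largest modulus of a coefficient in }F)$.*

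*Proof.* Take smooth $p_\nu\geq0$ on $K$ with $\sum p_\nu=\frac12$, the support of each $p_\nu$ being disjoint from its antipode. Put $g_\nu(a)=-\int_0^\pi p_\nu(e^{s\mathbf i}a)\,ds$. Then
$$g_\nu(e^{s\mathbf i}a)-g_\nu(a)=\int_0^s\big(p_\nu(e^{t\mathbf i}a)-p_\nu(-e^{t\mathbf i}a)\big)\,dt.\tag{3.3}$$
For a small $\eta>0$, choose $\omega_\nu$ equal to $0$ on the $\eta$-neighborhood of $\operatorname{supp}p_\nu$ and to $\pi/2$ on that of its antipode.

Sums are obtained by concatenation, so consider a term $c\cos F'$. Let $a,a'$ be its auxiliary registers, and let $a^1,\dots,a^4$ be the real coordinates of $a$. By induction there is a word $\mathsf F$ which multiplies $a$ on the left by $e^{\upsilon_{i+1}F'\mathbf i}$. Define:

- $\mathsf B_{q\nu}$, the letter along $V$ with coefficient $\eta^{-1}c\,\upsilon_ia^qg_\nu(a')$;
- $\mathsf W_\nu$, the letter with the same target and side as $V$, an orthogonal axis, and coefficient $\upsilon_{i+1}\omega_\nu(a')$;
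- $\mathsf E_q$, the word $\mathsf F$, followed by the letter $a'\mapsto e^{\eta\upsilon_{i+1}a^q\mathbf i}a'$, followed by $\mathsf F^{-1}$.

The required word is
$$\prod_{q,\nu}\mathsf W_\nu^{-1}\,\mathsf B_{q\nu}^{-1}\,\mathsf E_q\,\mathsf B_{q\nu}\,\mathsf E_q^{-1}\,\mathsf W_\nu.$$

Where $\upsilon_i=0$ it cancels. Elsewhere $\upsilon_{i+1}=1$, and $\mathsf E_q$ rotates $a'$ by the angle $s_q=\eta(e^{F'\mathbf i}a)^q$. The commutator then restores $a$ and $a'$, and moves the target along $V$ by $\eta^{-1}c\,\upsilon_ia^q$ times (3.3), evaluated at $a'$ and $s_q$.

Conjugation by $\mathsf W_\nu$ reverses the sign of the antipodal contribution to (3.3) and preserves the other. After summing over $\nu$, the integral therefore becomes $s_q$. The total displacement is $c\,\upsilon_i\langle a,e^{F'\mathbf i}a\rangle=c\,\upsilon_i\cos F'$. $\square$

We build formulas by two operations.

**Light operation.** Form a trigonometric polynomial, with frequencies at most $\lambda$ and subpolynomial coefficients, in boundedly many bounded formulas. In particular, we can apply any fixed smooth function up to a negligible error, using subpolynomially many terms. Indeed, Fourier tails beyond $\lambda^\epsilon$ are negligible for every $\epsilon>0$. By a diagonal argument, so are the tails beyond some subpolynomial degree $D_n$.

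**Heavy operation.** Form $\cos(Nf+\gamma)$ up to a negligible error, where $|N|\leq\Lambda^a$ and $a\geq1$. Here either $f$ is a bounded formula, or $f=\hat z_l$ and $N$ is an integer.

In the first case, apply (3.2) with the integer $\lambda$ and $g=Nf/\lambda$, and truncate the Fourier series of $\ell_\nu,h_\nu$ at degree $D_n$. The new inner terms have the same form, with $|N|$ replaced by at most $D_n|N|/\lambda$. Repeat until $|N|\leq\lambda$. In the second case, first apply (3.2) with $g=\hat z_l$, and then proceed with $\ell_\nu(\hat z_l)$ as argument, carrying $\pm h_\nu(\hat z_l)$ along with $\gamma$.

A heavy operation adds at most $2a\rho+2$ to the depth. It uses subpolynomially many terms, with coefficients at most $\lambda^{1+o(1)}$.

Our formulas consist of at most five nested *layers* of operations. Each layer receives three spare registers of its own, and each of its terms uses two of them as auxiliaries. The *work registers* are these fifteen and the target.

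**Lemma 3.4.** *Stop the word of such a formula at any moment, possibly after a fraction of a letter.*

1. *The resulting map moves only the work registers. It preserves their volume when the other registers are fixed.*
2. *It multiplies each work register by at most two factors, each produced by one unfinished operation. Up to a negligible error, such a factor is a function of the initial contents of the three registers of its layer, the cutoffs, the fraction, and the arguments of the operation. This function has frequency $\lambda^C$ for a light operation and $\Lambda^{Ca}$ for a heavy one.*

*Proof.* The first assertion holds for every letter.

At most one operation per layer is unfinished, and it has at most one unfinished term at each depth. At each depth, the finished terms merge into one gate. The unfinished term contributes an absolutely bounded number of letters and finished subwords. Apart from the arguments of the operation, these gates read only the three registers of the layer. They move only these registers and the target of the operation. Unfinished operations of inner layers act afterwards.

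Each of these gates has frequency $\lambda^C$ in the registers, the cutoffs, the fraction and the values of the finished subformulas. A light operation contributes an absolutely bounded number of them. A heavy one contributes at most $Ca\rho$, and its finished subformulas are, up to negligible errors, functions of $f$ whose $k$-th derivatives are $O(\Lambda^{(a+1)k})$ for $k\geq1$. Since $\lambda^{Ca\rho}=\Lambda^{Ca}$, the assertion follows. $\square$

## 4. Proof of Proposition 2.1

The construction depends on some integer vectors, the *mask vectors*, which will be chosen in §5.3. The estimates of this section are uniform in that choice.

### 4.1. Admissible Fields

Let $\pi_1,\dots,\pi_d$ be the first $d$ primes and let $\varpi$ be their product; $d$ is specified below. A *tier* is a number $e\in\{2,4,8,\dots\}$ with $\varpi^e\leq\lambda$. There are $O(n)$ tiers.

A *type* $\sigma$ at level $n$ consists of:

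- a window, with its $Q,\beta,c$;
- an elementary field $V_\sigma$ with target outside $Q$;
- a set $J$ of at most two further registers;
- a tier $e$ and an index $l\leq d$.

There are $O(n)$ types. The *variables* $v_\sigma$ of the type are the real components of the following functions:

- the reduced coordinates of the registers in $Q$ and $J$;
- the waves $\chi_{c'}\exp(iz_m^{\beta',c'})$, for $\beta'\in Q$ and all $c',m$;
- the two *counters* $\chi_c\exp(iNz_\beta^{\beta,c})$, with $N=n^3\varpi^e$ and $N=n^3(\varpi/\pi_l)^e$.

They do not involve the target, and their number is bounded in terms of $b$. Let $d$ be this bound plus $\dim D+4$. The flow $\Phi_\alpha^t$ acts on $v_\sigma$ by linear rotations with angular speeds at most $\mu\lambda^{1+o(1)}$.

In §4.3 we assign to each letter of level $n$ a type and an interval of $\vartheta$. These intervals, and the gaps between them, have length at least $\lambda^{-1-o(1)}$. Let $E_\sigma$ be the part of the window lying over the intervals of type $\sigma$.

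An *admissible field* is a sum
$$W=\sum_\sigma F_\sigma V_\sigma,\qquad F_\sigma=\Theta_\sigma(v_\sigma),\qquad\operatorname{supp}F_\sigma\subset E_\sigma,$$
given together with its *templates* $\Theta_\sigma$, which are smooth functions on Euclidean space. A sequence of admissible fields has *size* $s_n$ if the functions $\Theta_\sigma/s_n$ are subpolynomial. Put
$$\varepsilon_n=\mu_n\lambda_n^2\asymp\lambda_n^{3-b}.$$

### 4.2. Moving the Perturbation into the Windows

Let $W=\sum F_\sigma V_\sigma$ be admissible at level $n+1$, of size $\varepsilon_{n+1}$. For each $\sigma$, choose a pair $Q(\sigma)$ of blocks of the level $n$ clock which does not contain the target of $V_\sigma$. Put
$$\tau_\sigma=\mu^{-1}\tau_{Q(\sigma)}\circ\zeta,\qquad u_\sigma=-\int_0^{\tau_\sigma}F_\sigma\circ\Phi_\alpha^{-t}\,dt,\qquad L=\prod_\sigma\exp(u_\sigma V_\sigma).$$

Enlarge $E_\sigma$ to $\hat E_\sigma$ by flowing for times up to a large constant times $\mu^{-1}$. The gaps of level $n+1$ take much longer to cross, so the sets $\hat E_\sigma$ are disjoint. Each is defined by the level $n+1$ clock and is preserved by $V_\sigma$. Thus $L=\exp(u_\sigma V_\sigma)$ on $\hat E_\sigma$, and $L$ is the identity elsewhere. Since $[X_\alpha,V_\sigma]=0$,
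$$L_*(X_\alpha+W)=X_\alpha+\sum_\sigma(1-X_\alpha\tau_\sigma)\,(F_\sigma\circ\Phi_\alpha^{-\tau_\sigma})\,V_\sigma.\tag{4.1}$$

This field equals $X_\alpha$ outside the cores of level $n$. Consider a window with pair $Q$ and crossing time $T$, and identify its exit with its entrance by $\Phi_\alpha^T$. The crossing map of (4.1) is $\prod_{Q(\sigma)=Q}\exp(G_\sigma V_\sigma)$, where
$$G_\sigma(y)=\int_{-\tau_\sigma(y)}^{T-\tau_\sigma(\Phi_\alpha^Ty)}F_\sigma(\Phi_\alpha^ty)\,dt.$$
The limits of integration are $\mu^{-1}$ times fixed functions of $x$, and they coincide for $x\notin D'$. So $G_\sigma$ is a function of $(x,v_\sigma)$ depending linearly on $\Theta_\sigma$. If $W$ has size $s$, this function is $s/\mu$ times a subpolynomial one.

Next we define the *permanent mask* $R$. Let $C_1\geq3$ be an absolute constant, fixed in §5.3. The angles $\theta\in\mathbb T^2$ of the first two registers of block $1$ have four charts $c$. Choose invariant cutoffs $\chi'_c$ of these two registers, supported in the charts, such that the sets $\{\chi'_c=1\}$ cover $M$.

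For each register $j$ outside the clock and each of the four charts, take six vectors
$$k\in\mathbb Z^2,\qquad|k|\leq\Lambda^{C_1},\qquad|k\cdot\alpha|\leq\mu,\tag{4.2}$$
where $k\cdot\alpha=k_1+k_2\sqrt2$. Let $\psi_{j,c}\in\mathbb T^6$ have components $k\cdot\theta-\mu^{-1}(k\cdot\alpha)\,\tau_{\{1,2\}}\circ\zeta$. Define
$$R\colon\ y_j\mapsto y_j\prod_c\mathfrak m_{\chi'_c}(\psi_{j,c})\qquad(j\text{ outside the clock}).$$
Outside the cores $X_\alpha\psi_{j,c}=0$. Hence
$$Y'=(R\circ L)_*(X_\alpha+W)$$
also equals $X_\alpha$ there. Its crossing map is
$$\mathcal P=R^+\circ\prod_\sigma\exp(G_\sigma V_\sigma)\circ R^{-1},\qquad R^+=\Phi_\alpha^{-T}\circ R\circ\Phi_\alpha^T.\tag{4.3}$$
For $x\notin D'$ we have $R^+=R$ and $G_\sigma=0$.

### 4.3. The Program

We now write $\mathcal P$, up to a negligible error, as a word.

**Decomposition into gates.** The maps $R^{-1}$ and $R^+$ are products of boundedly many gates. The field $V_\sigma$ is elementary for the present reduced coordinates, unless it is a left multiplication on a register of a block. In that case it generates $w_j\mapsto ge^{s\iota}g^{-1}w_j$, where $g$ is the reduced coordinate of a register in the reference block of $\sigma$.

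To handle this case, take a partition of unity $p_1+p_2=1$ on $K$ and null-homotopic maps $g_\nu\colon K\to K$ equal to the identity on $\operatorname{supp}p_\nu$. Then
$$ge^{G_\sigma\iota}g^{-1}=\prod_{\nu=1,2}g_\nu(g)\,e^{p_\nu(g)G_\sigma\iota}\,g_\nu(g)^{-1}.$$
So $\mathcal P$ is a product of $O(n)$ gates with targets outside $Q$, of three classes:

- (i) *controlled* gates, with coefficient $G_\sigma$ or $p_\nu(g)G_\sigma$, which we write as $G(v)$ with $v\in[-1,1]^d$;
- (ii) gates composing the multiplications by $g_\nu(g)^{\pm1}$;
- (iii) gates composing $R^{-1}$ and $R^+$.

**The temporary mask.** For each register $j$ take twelve vectors
$$k\in\mathbb Z^b,\qquad|k|\leq\Lambda,\tag{4.4}$$
and let $\psi_j,\psi'_j\in\mathbb T^6$ have components $k\cdot\hat z$. Define
$$U\colon\ w_j\mapsto\mathfrak m(\psi_j)\,w_j\,\mathfrak m(\psi_j')\qquad(j\text{ outside }Q).$$
The program first performs $U$, then the conjugate by $U$ of each gate of $\mathcal P$, and finally $U^{-1}$. The *plain value* of a function $f$ is $f\circ U^{-1}$.

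Left and right multiplications commute. So the conjugate of a gate can be performed in three steps:

1. remove the mask of the target on the side where the gate acts;
2. apply the gate, with the plain value of its coefficient;
3. restore that mask.

**The mask on the opposite side stays in place.** We thus get two more classes of gates:

- (iv) removals and restorations of masks;
- (v) gates composing $U^{\pm1}$.

**Formulas for the coefficients.** At the entrance of the window, every wave has the form
$$\chi_{c'}e^{ik\cdot\theta^{\beta',c'}}=\chi_{c'}\,e^{ik\cdot\Delta}\,e^{i(kA_n^{-1})\cdot\hat z},\qquad\Delta=\theta^{\beta',c'}-\theta^{\beta,c}.$$
The function $\Delta$ is invariant. After a fixed invariant partition of unity, its components have real lifts. So the wave is a fixed polynomial in fixed invariant functions $f$, and in functions $\cos(Nf+\gamma)$ and $\cos(N\hat z_l+\gamma)$. The same holds with another fixed invariant cutoff in place of $\chi_{c'}$, which covers the phases of $R$ and $R^+$.

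Consequently all coefficients are given, up to negligible errors, by formulas with the following layers, listed from the inside out:

1. (heavy) functions $\cos(N\hat z_l+\gamma)$;
2. (light) the coefficients of $U$, and plain values of fixed invariant functions;
3. (heavy) functions $\cos(Nf+\gamma)$, where $f$ is such a plain value;
4. (light) fixed smooth functions of the preceding ones, of $x$, and of the constants $\mu^{-1}k\cdot\alpha\in[-1,1]$ from (4.2);
5. (light) for a controlled gate, the Fourier series of $G$ in the plain values of $v$.

All multipliers $N$ are at most $\Lambda^{C_1+1}$. Classes (iv) and (v) use only layers 1 and 2, with $|N|\leq\Lambda$, and their primitives involve only $Q$. No coefficient involves more than two spare registers, so fifteen auxiliary registers are always available.

We apply Lemma 3.3, with cutoff $\upsilon_0$ in class (i). In each later class we use one cutoff, equal to $1$ near the supports of all letters of the earlier classes. The word for $U^{-1}$ is the formal inverse of the word for $U$. By the sentence following (4.3), these cutoffs do not alter the total product.

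**Running the word.** A letter $\exp(FV)$ is performed over its interval by adding $(X_\alpha\mathsf s)FV$ to $X_\alpha$, where $\mathsf s(\vartheta)$ is a rescaled fixed function rising from $0$ to $1$.

Call *slots* the intervals $[2\pi j/n^3,2\pi(j+1)/n^3]$. The gates of $U$ and $U^{-1}$ are placed in the first and last thirds of the window, and all others in the middle third. A gate which is not controlled gets one slot. Its subpolynomially many letters are evenly spaced in that slot.

For a controlled gate, extend $G$ periodically using a fixed cutoff, and expand it in Fourier series. Tier $e$ treats the modes with
$$2^{e/2-2}<|m|_\infty\leq2^{e-2},$$
and the first tier also treats $m=0$. The modes beyond the last tier exceed a positive power of $\lambda$, so their sum is negligible.

Each tier gets three consecutive slots, each cut into $\varpi^e$ equal *steps*. Fix a smooth $1$-periodic function $\Gamma$ with $|\Gamma|\leq1$ and $\Gamma(s)=s$ for $|s|\leq\frac14$. In step $j$, where $n^3\varpi^e\vartheta/2\pi=j+u$ and $0\leq u\leq1$, we perform the word for
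$$c_j\cos(m\cdot v)+c_j'\sin(m\cdot v),\qquad m_l=\pi_l^e\,\Gamma(j/\pi_l^e).\tag{4.5}$$
Its letters occupy the same compact subintervals of $0<u<1$ in every step.

By the Chinese remainder theorem, every mode of the tier occurs in a step of the middle slot. In one such step we let $c_j,c'_j$ be its Fourier coefficients. All other $c_j,c'_j$ are zero.

To switch the steps on and off slowly, we multiply each $\upsilon_i$ by $\upsilon'_i(j/\varpi^e)$. The $\upsilon_i'$ are translates of fixed nested cutoffs, equal to $1$ on the middle slot and supported inside the three slots. A step with $c_j=c_j'=0$ still has trivial product.

The whole program uses $O(n^2)$ slots, so it fits in the window. Its layout does not depend on the templates of $W$.

Call *control letters* the outermost letters $\mathsf B^{\pm1}$ of (4.5). They are the only letters that depend on $W$, and they depend on it linearly. Summing over all windows, the field that runs the program is
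$$X_\alpha+S_n+\mathcal CW,$$
where $\mathcal CW$ comes from the control letters and $S_n$ from the others.

**Lemma 4.1.** *The field $S_n$ is admissible of size $\varepsilon_n$. If $W$ has size $s$, then $\mathcal CW$ is admissible of size $s$, with templates linear in those of $W$.*

*Proof.* A letter reads at most two registers outside $Q$, and its constant is at most $\lambda^{1+o(1)}$. Its interval has length at least $\lambda^{-1-o(1)}$. This gives the amplitude $\varepsilon_n\lambda^{o(1)}$. The functions $x$, $\vartheta$ and $e^{i\hat z_l}$ are fixed smooth functions of the variables. So letters outside the steps have templates of the required size.

Inside the steps, a letter of $S_n$ is either independent of $m$ or proportional to a single $m_l$. Give it the corresponding tier and index. The first counter determines $u$. The second counter and $u$ determine $j/\pi_l^e$ modulo $1$. Finally $j/\varpi^e=n^3\vartheta/2\pi-u/\varpi^e$. All these expressions have subpolynomial derivatives. Hence the copies of one letter in all the steps of a tier together have a single template of size $\varepsilon_n$. Only subpolynomially many such templates are added.

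For the control letters we use $\vartheta$ directly. In tier $e$, each derivative costs $\varpi^e\lambda^{o(1)}$, and $\varpi^e$ is bounded by a constant times a fixed power of $1+|m|$. For every $A$, the Fourier coefficient is at most $(s/\mu)\lambda^{o(1)}(1+|m|)^{-A}$. This absorbs the cost, and $X_\alpha\vartheta=\mu\alpha_\beta$ cancels the factor $\mu^{-1}$. $\square$

### 4.4. The Fields $Y_n$

Put $W_n^{(0)}=S_n$ and $W_n^{(i+1)}=\mathcal CW_{n+1}^{(i)}$. For each fixed $i$, Lemma 4.1 shows that $W_n^{(i)}$ has size $\varepsilon_{n+i}$.

Choose $j(n)\leq n$ tending to infinity so slowly that, for $1\leq i\leq j(n)$, the templates of $W_n^{(i)}$ have $C^{j(n)}$ norm at most $\varepsilon_{n+i-1}$. Define
$$W_n=\sum_{i\leq j(n)}W_n^{(i)},\qquad Y_n=X_\alpha+W_n.$$
For each fixed $I$, the part of this sum with $i\geq I$ has size $\varepsilon_{n+I}$. By linearity, $W_n-S_n-\mathcal CW_{n+1}$ has size $\varepsilon_{n+I}$ for every $I$. Therefore
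$$Y_n\approx\hat Y_n:=X_\alpha+S_n+\mathcal CW_{n+1}.\tag{4.6}$$
The variables have frequency $\lambda^3$ and $W_n$ has size $\varepsilon_n$. So $Y_n$ is moderate and satisfies assertion (1).

### 4.5. The Conjugacies $H_n$

Take $W=W_{n+1}$ in §4.2. In a window let
$$P(y)=\Phi_{\hat Y_n}^{s}\big(\Phi_{Y'}^{-s}(y)\big),$$
where $s$ is the time elapsed since entrance. Both fields move the blocks of $Q$ as $X_\alpha$ does, so $P$ is a diffeomorphism of the window and $P_*Y'=\hat Y_n$. It is the identity near the entrance and near the lateral boundary.

Suppose first that every finished gate has its exact coefficient. The finished part of the program is then a composition of an absolutely bounded number of maps of frequency $\Lambda^C$. These are partial permanent and temporary masks, a product of gates $\exp(G_\sigma V_\sigma)$ with disjoint supports, and an unfinished part of one such gate. The negligible errors of the $O(n)$ actual gates remain negligible after conjugation by these maps, and so does their product.

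Lemma 3.4 treats the unfinished gate. The entrance point and $R$ have frequency $\Lambda^C$. Hence $P$ has frequency $\Lambda^C$. Inverting the same factors gives this bound for $P^{-1}$.

The crossing maps of $\hat Y_n$ and $Y'$ agree up to a negligible error, so $P\approx\mathrm{id}$ near the exit. We cut off this error there and extend $P$ by the identity outside the windows. Then
$$H_n=P\circ R\circ L$$
and its inverse have frequency $\Lambda^C$, and $(H_n)_*Y_{n+1}\approx Y_n$ by (4.6). This proves Proposition 2.1 for every sufficiently large absolute $C_*$. $\square$

## 5. Proof of Proposition 2.2

Decompose a function as $\Psi=\sum_{k\in\mathbb Z^b}\Psi_k$, where $\Psi_k(t\cdot y)=e^{ik\cdot t}\Psi_k(y)$. We say that $\Psi$ has *spectrum in* $\Omega\subset\mathbb R$ if the sum of the $\Psi_k$ with $k\cdot\alpha\notin\Omega$ is negligible. We say that $\varphi$ has *zero mean on a team* if its integral over that team vanishes for all values of the other registers. Put $\delta=\Lambda^{-b/2}$.

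Paragraphs 5.1–5.3 prove the following statement.

**Lemma 5.1.** *The mask vectors can be chosen so that there is a set $\Omega_n\subset\{\delta<|\omega|\leq\Lambda^C\}$, with at most $\Lambda^C$ elements, having this property. For every $\varphi$ of frequency $\lambda^{C_*}$ there is a function $\bar\varphi$ of the clock alone such that:*

1. *$\varphi\circ H_n-\bar\varphi\circ L$ has spectrum in $\Omega_n$;*
2. *$\bar\varphi\circ L$ has frequency $\Lambda^{C_*}$;*
3. *$\bar\varphi=0$ if $\varphi$ has zero mean on the team which is not the clock.*

### 5.1. Averaging over the Masks

We localize $\varphi^\sharp=\varphi\circ P\circ R$ by a partition of unity made of functions of $\zeta$. Its members are called *patches*.

Each letter gets a patch. It is the product of a cutoff in $\vartheta$, varying only in the adjacent gaps, and a cutoff in $x$ equal to $1$ on the supports of all letters. The patches of letters of $U^{\pm1}$ are kept in the outer thirds. The rest of $M$ forms one patch.

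Each patch of a letter in the middle third is split in two by a cutoff $\upsilon^*(x)$. This cutoff equals $1$ near the supports of the letters of classes (i)–(iv), and is supported where the cutoff of $U$ equals $1$. The parts carrying $\upsilon^*$ are the *central* patches, and all other patches are *outer*. There are at most $\lambda^2$ patches, each of frequency $\lambda^C$.

**Outer patches.** Here $\varphi^\sharp\approx\varphi\circ U'\circ R$, where $U'$ is an initial part, possibly empty, of the word for $U$. Regard the phases $\psi_{j,c}$ of $R$ as independent variables and average over them. For each $j$, one of the four factors is Haar distributed. So the average is the integral of $\varphi\circ U'$ over all registers outside the clock.

The letters of $U'$ read only $Q$ and spare registers. Thus $U'$ acts on the other team by translations independent of that team, and its action elsewhere does not depend on that team. The average therefore vanishes under the hypothesis of (3).

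**Central patches.** Just before the current gate, every register outside $Q$ other than the target carries both temporary masks. The target carries at least the mask on the side opposite to the gate.

Select this mask for the target, and the left mask for each auxiliary register. The selected phases occur neither in the plain state nor in the formula of the current gate. Averaging over them makes the work registers independent and Haar distributed before the gate. By Lemma 3.4(1), they remain so during the gate.

This first average therefore replaces $\varphi$ by its integral over the work registers, and the unfinished word disappears. Now average over the temporary phases of the remaining registers outside $Q$. The result is the integral of $\varphi$ over all registers outside $Q$. It too vanishes under the hypothesis of (3).

Let $\bar\varphi$ be the sum of these final averages, multiplied by their patches. It depends only on the clock and satisfies (3). As $\lambda^{C_*}\leq\Lambda$, the function $\bar\varphi\circ L$ has frequency $\Lambda^C$ with $C$ independent of $C_*$. We fix $C_*$ large enough for (2) and for §4.5.

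Up to a negligible error, $\varphi^\sharp-\bar\varphi$ is now a sum of one term for each outer patch and two for each central patch. Each term has mean zero with respect to the mask phases over which we averaged at that stage. We call them its *protecting phases*. Their vectors enter the term only through the corresponding masks.

### 5.2. Counting Frequencies

We compose each term with $L$ and restrict it to an orbit $t\mapsto t\cdot y$ of $\mathbb T^b$. Along this orbit, every angle $k\cdot\theta^{\beta,c}$ equals $k\cdot t$ plus a constant, whatever the block and chart. We call these linear functions of $t$ *phases*, and we write $z'$ for the phases $z$ of level $n+1$. The phase of a mask vector is $k\cdot\theta$ or $k\cdot z$.

For a given term, the *heavy phases* are:

- $z_1,z_2,z_3$ and $z'_1,z'_2,z'_3$;
- the phase $z_l$ of the unfinished operation of layer 1, if there is one;
- the mask phases of the six auxiliary registers of layers 1 and 3.

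Each register has at most $36$ mask phases. So **the number of heavy phases is absolutely bounded**.

The *light phases* are all the other $\theta_l$, $z_l$, $z'_l$ and mask phases, and the multiples $Nz_l$ whose cosines are outputs of layer 1 for the current gate. For the second term of a central patch we omit these multiples. The number of light phases is bounded in terms of $b$ and $r$.

We use three classes of functions on a patch.

- A function is *regular* if, along each orbit and up to a negligible error, it is a bounded smooth function of these phases, for which each derivative in a heavy phase costs $\Lambda^C$ and each derivative in a light phase costs $\lambda^C$. The bounds are uniform in the orbit.
- It is *tiny* if it is $\Lambda^{C-b}$ times a regular function.
- It is *pure* if it is a regular function of the heavy phases alone, plus a tiny function.

The chain rule gives two rules. A function of frequency $\lambda^C$ of regular arguments is regular. A function of frequency $\Lambda^C$ of pure arguments is pure, and hence regular, since $b\gg C$.

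**Claim.** *Every term, composed with $L$, is regular.*

The functions $u_\sigma$ and $G_\sigma$, and the partial integrals of the coefficients of (4.1), are functions of $z_1,z_2,z_3$ and $z'$ along the orbit. The counters of level $n+1$ involve only $z'_1,z'_2,z'_3$. So all these functions are tiny.

It follows that $x$, $\vartheta$, the cutoffs, and the fixed invariant functions are pure when evaluated at $L(y)$ or at its entrance point. Likewise, each mask angle and each $N\hat z_l$ is its own phase plus a correction depending only on $z$ and $z'$. The exponential of this correction is pure.

Hence, just before the current gate, the reduced coordinates of all registers are regular. Those of the auxiliary registers of layers 1 and 3 are pure.

The argument of an unfinished operation of layer 1 is pure by the choice of heavy phases. The argument of an operation of layer 3 is the plain value of a fixed invariant function. In class (iii) it involves only the clock, which has no permanent mask. In class (i), the nesting of the cutoffs ensures that $R$ has been completely removed wherever the letters act. Class (ii) does not need layer 3. So this argument is pure too.

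By Lemma 3.4(2), the factors produced by heavy operations are pure. The outputs of finished operations are regular, so the factors produced by light operations are regular. Composing with $\varphi$, multiplying by the patch and averaging over phases all preserve regularity. This proves the claim.

The corrections to the mask angles do not involve mask phases. So each term still has mean zero in its protecting phases.

Expand each term in Fourier series in all its phases. Up to a negligible error, heavy indices are at most $\Lambda^{C+1}$ and light indices at most $\lambda^{C+1}$. We take $\rho$ so large that there are at most $\Lambda$ choices of light indices. Summing over the patches leaves at most $\Lambda^C$ frequencies, independent of $\varphi$ and of the orbit. Each has the form
$$\omega=m\,(k\cdot\alpha)+\omega'\quad\text{(outer)},\qquad\omega=m\,\mu\,(k\cdot\alpha)+\omega'\quad\text{(central)}.\tag{5.1}$$
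Here $m$ is a nonzero integer, $k$ is the vector of a protecting phase, and $\omega'$ does not depend on $k$.

For outer patches the number of frequencies is at most $\Lambda^{C_0}$, with **$C_0$ independent of $C_1$**. Indeed, on these patches layer 3 is absent and the multipliers of layer 1 are at most $\Lambda$. A vector (4.2) contributes only its own phase, a bounded multiple of $\tau_{\{1,2\}}$, and a tiny correction.

### 5.3. Choice of the Masks

Put $C_1=C_0+3$. Choose all mask vectors independently and uniformly in the sets (4.2) and (4.4). Index the expressions (5.1) by the gate, the choice of heavy $z_l$, the stage of averaging and the Fourier indices. This index set does not depend on the vectors and satisfies the same bounds. For each expression, we condition on all vectors except $k$.

By the pigeonhole principle, (4.2) has at least $c\mu\Lambda^{C_1}\geq\Lambda^{C_1-1}$ solutions. Their values $k_1+k_2\sqrt2$ are $c\Lambda^{-C_1}$-separated. As $\delta\ll\Lambda^{-C_1}$, at most one of them gives $|\omega|\leq\delta$. So the probability that some outer frequency lies in $[-\delta,\delta]$ is at most $\Lambda^{C_0+1-C_1}=\Lambda^{-2}$.

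The set (4.4) has about $\Lambda^b$ elements. By (3.1), at most $O(1+\delta\mu^{-1}\Lambda^{b-1})=O(\Lambda^{b/2})$ of them give $|\omega|\leq\delta$. So the probability that some central frequency lies in $[-\delta,\delta]$ is $O(\Lambda^{C-b/2})$.

Hence there is a choice for which all frequencies (5.1) satisfy $|\omega|>\delta$. Let $\Omega_n$ be their set. It depends only on the vectors of level $n$, so the choices at different levels do not interfere. This proves Lemma 5.1. $\square$

### 5.4. Time Averages

**Lemma 5.2.** *Let $X_{n+1}\approx Y_{n+1}$, and let $\Psi$ have frequency $\Lambda^C$ and spectrum in $\Omega_n$. Then $\|\mathcal A^{X_{n+1}}_{T,\xi}\Psi\|_{C^0}$ is negligible, uniformly for $T\geq\Lambda^b$ and $\operatorname{dist}(\xi,\Omega_n)\geq\delta$.*

*Proof.* We may assume $C\geq3$. We use Sobolev norms, so that $\|\Psi\|_{H^k}=O(\Lambda^{Ck})$. Discard the negligible modes and put $\Psi'=(X_\alpha-i\xi)^{-1}\Psi$. Then $\|\Psi'\|_{H^k}\leq\delta^{-1}\|\Psi\|_{H^k}$, and
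$$\Psi\approx(X_{n+1}-i\xi)\Psi'-W_{n+1}\Psi'.$$
Integrate by parts in time. Up to a negligible error, the average of $\Psi$ with weight $\kappa$ is the sum of the average of $-\Psi'/T$ with weight $\kappa'$ and that of $-W_{n+1}\Psi'$ with weight $\kappa$. Since $\varepsilon_{n+1}\asymp\Lambda^{3-b}$, both new functions have $H^k$ norm $O(\Lambda^{-1}\Lambda^{Ck})$.

The fields $V_\sigma$ preserve each mode. The coefficients of $W_{n+1}$ satisfy $X_\alpha^jF_\sigma=O(\Lambda^{(2-b+o(1))j})$, so they have spectrum in $[-\Lambda^{3-b},\Lambda^{3-b}]$. Thus the distance from $\xi$ to the spectrum decreases by at most $\Lambda^{3-b}\ll\delta$.

We can therefore repeat the step any fixed number $A$ of times. The Sobolev inequality then bounds the average by $O(\Lambda^{-A})$ times a power of $\Lambda$ independent of $A$. $\square$

### 5.5. End of the Proof

In a compact interval of $(0,\infty)$, the set of $s$ for which some nonzero multiple of $s$ lies within $\delta$ of $\Omega_n$ has measure $O(\Lambda^C\delta)$. This is summable in $n$. Also $\operatorname{dist}(0,\Omega_n)>\delta$. By the Borel–Cantelli lemma, almost every $s$ satisfies $\operatorname{dist}(s\mathbb Z,\Omega_n)\geq\delta$ for all large $n$. Fix such an $s$.

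Apply Lemma 5.1 to $\varphi_n$, and put
$$c_n=\int\bar\varphi_n,\qquad\varphi'=(\bar\varphi_n-c_n)\circ L.$$
By Lemma 5.2, the averages of $(\varphi_n-c_n)\circ H_n-\varphi'$ along $(H_{n+1})_*X_{n+2}\approx Y_{n+1}$ are negligible.

We claim that $\varphi'$ has zero mean on the clock of level $n$. Fix all the other registers. They include the clock of level $n+1$, so they determine which set $\hat E_\sigma$, if any, contains the point. Thus $L$ acts as a single gate or as the identity. If the target lies in the level $n$ clock, the gate preserves the volume of that clock. Otherwise it does not move that clock. In both cases the integral of $\varphi'$ is $\int(\bar\varphi_n-c_n)=0$.

At level $n+1$ this team is no longer the clock, and $\varphi'$ has frequency $\lambda_{n+1}^{C_*}$. Lemma 5.1 at level $n+1$ therefore gives $\overline{\varphi'}=0$, so $\varphi'\circ H_{n+1}$ has spectrum in $\Omega_{n+1}$. By Lemma 5.2, its averages along $X_{n+2}$ are negligible for $T\geq\lambda_{n+2}^b$ and $\xi\in s\mathbb Z$.

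Adding the two estimates proves Proposition 2.2, and with it Theorems A and B. $\square$

## 6. Final Remarks and Problems

### 6.1. On the Dimension

We have not computed the absolute exponents, and the dimension given by the proof is very large. The method says nothing about the first dimension beyond [Ko, Fo, Ma].

**Problem 6.1.** Does Conjecture 1.2 hold in dimension $4$? What is the least dimension of a simply connected manifold with a cohomology-free vector field?

### 6.2. On the Topology

The product structure lets one part of the manifold locate the windows while the rest is masked. The group structure provides two commuting transitive actions, so that one mask can stay in place while the other is removed. High-dimensional spheres have neither feature.

**Problem 6.2.** Does some sphere $S^{2m+1}$, $m\geq2$, carry a cohomology-free vector field?

### 6.3. On the Spectrum

Cohomology-free flows are minimal and preserve a smooth volume form [Ko, §2.1]. Ours have no nonconstant continuous eigenfunctions, by the lifting argument after Corollary 1.3. The proof does not exclude measurable ones.

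**Problem 6.3.** Can a cohomology-free flow be weakly mixing, or mixing, with respect to its invariant volume?
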